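\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[1]{\langle #1\rangle}

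\begin{document}

\title[Commuting contractions]{Commuting contractions with an isometric functional calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the weak$^*$-closed algebra generated by two commuting contractions whose $H^\infty$ functional calculus on the bidisc is isometric. We show that each weak$^*$-continuous functional on this algebra is given by one pair of vectors, and that the algebra is hyperreflexive with an absolute constant. No stability or spectral hypothesis is needed, and the same results hold for $d$-tuples with a unitary dilation. We end by showing that two commuting contractions with dominating Taylor spectrum have a non-trivial common invariant subspace.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The theory of dual algebras grew out of Brown's proof that subnormal operators have invariant subspaces \cite{Br}. Its central results concern the class $\bA$ of contractions with an isometric $H^\infty$ functional calculus. Brown, Chevreau and Pearcy showed that such a contraction has non-trivial invariant subspaces \cite{BCP}. Bercovici \cite{Ber88} and Chevreau \cite{Che} showed that each weak$^*$-continuous functional on the algebra it generates has the form $A\mapsto\ip{Ax,y}$. This is called property $(\bA_1)$. Brown and Chevreau showed that the algebra is reflexive \cite{BC}. See \cite{BFP} for background.

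It is a long-standing problem whether these three theorems hold for two commuting contractions with an isometric functional calculus on the bidisc. As far as we know, all earlier answers need further hypotheses. Bercovici and Li treated such pairs under a stability assumption of type $C_{00}$ \cite{BL}. Kosiek, Octavio and Ptak proved reflexivity for certain pairs with dominating left essential spectrum \cite{KOP}. Eschmeier \cite{Esc}, and Kosiek and Octavio \cite{KO}, found common invariant subspaces when the Harte spectrum is dominating. Ambrozie and M\"uller replaced the Harte spectrum by the larger Taylor spectrum for tuples of class $C_{00}$ \cite{AM}. Commuting isometries were dealt with by Bercovici \cite{Ber94}. An isometric functional calculus, however, forces neither stability nor any spectrum inside the bidisc.

In this paper we prove all three theorems for every such pair, and for every such $d$-tuple which has a unitary dilation. We obtain hyperreflexivity in place of reflexivity.

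Our starting point is an idea of Fuller and Yang \cite{FY}. They analyse the algebra of a $2$-graph through the single row-isometry formed by the words of a fixed degree $(k,l)$ with $k,l>0$. They show that the subspace spanned by the wandering vectors of this one row-isometry is invariant for the whole algebra, and they compare its minimal dilation with the joint dilation \cite[Lemmas 4.4 and 4.7]{FY}. We use the same reduction in the commutative case, which they set aside. Here the row-isometry is the product $V=U_1\cdots U_d$ of the dilating operators, which we call the diagonal. The asymptotic behaviour of the individual contractions plays no role.

Section \ref{sec: prelim} fixes notation. In Section \ref{sec: diag} we show that the Wold decompositions of $V$ and $V^*$ control the whole algebra. The wandering parts make cross terms negligible, and the residual parts are modules over $L^\infty$.

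The main result of Section \ref{sec: fact} is Theorem \ref{thm: fact}. It gives property $(\bA_1)$, and says moreover that a nearby functional can be factored by nearby vectors. The proof follows Brown's iteration. Correcting errors inside a residual part is a device from the one-variable theory \cite{BCP, Ber88, Che}; see also \cite{BP}. We replace the approximate factorisation used there by an elementary estimate for Gaussian vectors.

In Section \ref{sec: hyper} we prove hyperreflexivity (Theorem \ref{thm: hyper}). This appears to be new even for one contraction in $\bA$. It was known for the unilateral shift by Davidson \cite{Dav}, and for contractions with the much stronger property $(\bA_{\aleph_0})$ by Bercovici \cite{Ber98}. We borrow from \cite{Ber98} the comparison of a pair of vectors with a sequence of pairs moving off to infinity. The averaging which produces a symbol is familiar from the theory of Toeplitz operators.

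In Section \ref{sec: spec} we show that commuting pairs of contractions with dominating Taylor spectrum have common invariant subspaces (Theorem \ref{thm: taylor}).

Two limitations should be noted. Our factorisation constant is absolute, but it is not the optimal constant known for $d=1$. For $d\geq3$ we assume a unitary dilation, and we do not know whether this is necessary.

\section{Preliminaries and Notation}\label{sec: prelim}

\subsection{\texorpdfstring{The class $\bA$}{The class A}}
\noindent Hilbert spaces are separable, and inner products are linear in the first variable. For a pair of vectors we put $\|(x,y)\|=\max\{\|x\|,\|y\|\}$. For $\alpha\in\bN^d$, the notation $\alpha\to\infty$ means $\min_j\alpha_j\to\infty$.

We regard $H^\infty=H^\infty(\bD^d)$ as a weak$^*$-closed subalgebra of $L^\infty(\bT^d)$, and write $Q$ for its predual. A bounded sequence in $H^\infty$ converges weak$^*$ precisely when it converges pointwise on $\bD^d$. Let $\P\subseteq H^\infty$ be the polynomials. By Fej\'er's theorem the unit ball of $\P$ is weak$^*$ dense in that of $H^\infty$. Hence restriction identifies $Q$ isometrically with a closed subspace of $\P^*$.

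\begin{defn}
A commuting tuple $T=(T_1,\ldots,T_d)$ on $\H$ is of \emph{class $\bA$} if there is a weak$^*$-continuous isometric unital homomorphism $\Phi:H^\infty\to\B(\H)$ with $\Phi(z_j)=T_j$ for each $j$. We write $\fA_T$ for the range of $\Phi$.
\end{defn}

By the Krein--\v Smulian theorem $\fA_T$ is weak$^*$-closed and $\Phi$ is a weak$^*$ homeomorphism onto it. Thus $\fA_T$ is the unital weak$^*$-closed algebra generated by $T$, and its predual is $Q$.

\begin{example}
Multiplication by the coordinates on $L^2(\bT^2)$ is a pair of class $\bA$ with no spectrum in $\bD^2$. If $S$ is the unilateral shift, then $(S\otimes I,I\otimes S^*)$ is of class $\bA$, and neither entry is of class $C_{00}$. One stays in $\bA$ on adding as a direct summand any pair with a weak$^*$-continuous contractive functional calculus.
\end{example}

\begin{defn}
For $X\in\B(\H)$ let
\[
\kappa(X)=\sup\{\|P_\M^\perp XP_\M\|:\M\text{ is invariant for }T_1,\ldots,T_d\}.
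\]
The algebra $\fA_T$ is \emph{reflexive} if $\kappa(X)=0$ implies $X\in\fA_T$. It is \emph{hyperreflexive} with constant $C$ if $\dist(X,\fA_T)\leq C\kappa(X)$ for all $X$.
\end{defn}

\subsection{Unitary dilations}
A \emph{unitary dilation} of $T$ is a commuting tuple of unitaries $U$ on a space $\K\supseteq\H$ with $T^\alpha=PU^\alpha|_\H$ for all $\alpha\in\bN^d$. Here $P$ is the projection onto $\H$. Every commuting pair of contractions has one, by And\^o's theorem \cite{And}.

\emph{Until the end of Section \ref{sec: hyper}, $T$ is a tuple of class $\bA$ with a unitary dilation $U$.} We may assume that $\K=\bigvee_{\alpha\in\bZ^d}U^\alpha\H$.

By the spectral theorem $\K=\int^\oplus\K_z\,d\mu(z)$ for a probability measure $\mu$ on $\bT^d$, with $U_j$ acting as multiplication by $z_j$. The von Neumann algebra generated by $U$ is $L^\infty(\mu)$. We assume nothing about $\mu$. For $x,y\in\K$ put
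\[
(x\cdot y)(z)=\ip{x(z),y(z)}\quad\text{and}\quad |x|(z)=\|x(z)\|.
\]
For $c\in L^1(\mu)$ define $[c]\in\P^*$ by $[c](p)=\int pc\,d\mu$. Then $\|[c]\|\leq\|c\|_1$ and $[x\cdot y](p)=\ip{p(U)x,y}$.

Let
\[
\K_+=\bigvee_{\alpha\in\bN^d}U^\alpha\H\quad\text{and}\quad\K_-=\bigvee_{\alpha\in\bN^d}U^{-\alpha}\H .
\]
Checking on the spanning vectors gives
\begin{equation}\label{eq: compress}
[x\cdot y](p)=\ip{p(T)Px,Py}\qquad(x\in\K_+,\ y\in\K_-,\ p\in\P).
\end{equation}
In particular $[x\cdot y]\in Q$ whenever $x\in\K_+$ and $y\in\K_-$.

\section{The Diagonal Isometry}\label{sec: diag}

\noindent Let $v=z_1\cdots z_d$ and $V=v(U)$. Then $V$ restricts to an isometry on $\K_+$, and $V^{-1}$ restricts to an isometry on $\K_-$. In this section we show that these two isometries carry the information we need about the whole tuple.

\begin{defn}
The \emph{residual spaces} are
\[
\R_+=\bigcap_{n\geq0}V^n\K_+\quad\text{and}\quad\R_-=\bigcap_{n\geq0}V^{-n}\K_-.
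\]
We write $R_+$ and $R_-$ for the projections of $\K$ onto them.
\end{defn}

The first lemma is the commutative counterpart of \cite[Lemmas 4.4 and 4.7]{FY}. In this setting it is elementary, and part (i) goes back at least to \cite{BCL}.

\begin{lem}\label{lem: residual}
\begin{enumerate}
\item[(i)] The spaces $\R_+$ and $\R_-$ reduce every $U_j$.
\item[(ii)] If $x\in\K$, then $\dist(U^\alpha x,\K_+)\to0$ and $\dist(U^{-\alpha}x,\K_-)\to0$ as $\alpha\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $V^n\K_+$ is invariant for $U_j$. Since $U_j^{-1}V=\prod_{i\neq j}U_i$, we also have $U_j^{-1}V^{n+1}\K_+\subseteq V^n\K_+$. So $\R_+$ reduces $U_j$. The spaces $V^{-n}\K_+$ increase and have dense union in $\K$. If $\min_j\alpha_j\geq n$, then $U^{-\alpha}\K_+\supseteq V^{-n}\K_+$. This gives the first half of (ii). The statements for $\R_-$ and $\K_-$ follow on replacing $U$ by $U^{-1}$.
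\end{proof}

Thus $R_\pm$ are decomposable, and a vector in $\R_\pm$ stays in $\R_\pm$ when multiplied by any measurable function which keeps it square integrable. Choosing a vector of maximal support and normalising it pointwise, we obtain Borel sets $E_\pm$ and vectors $\zeta_\pm\in\R_\pm$ such that $|\zeta_\pm|=1_{E_\pm}$ and every vector in $\R_\pm$ vanishes off $E_\pm$.

The wandering parts disappear in the limit, uniformly over the unit ball of $\P$.

\begin{lem}\label{lem: vanish}
Let $x,y\in\K$ and $\eps>0$. For all large $n$, all $a\in V^n\K_+$ and all $b\in V^{-n}\K_-$,
\[
\|[a\cdot y]-[a\cdot R_+y]\|\leq\eps\|a\|\quad\text{and}\quad\|[x\cdot b]-[R_-x\cdot b]\|\leq\eps\|b\|.
\]
\end{lem}

\begin{proof}
For $p\in\P$ we have $p(U)a\in V^n\K_+$. Hence
\[
|\ip{p(U)a,y-R_+y}|\leq\|p\|\,\|a\|\,\|P_{V^n\K_+}(y-R_+y)\|.
\]
The last factor tends to $0$, since $P_{V^n\K_+}$ decreases to $R_+$. The second estimate follows in the same way from $p(U)^*b\in V^{-n}\K_-$.
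\end{proof}

The isometry of $\Phi$ allows us to move any functional far out along the diagonal. Note that
\begin{equation}\label{eq: shift}
[V^nx\cdot V^{-n}y](p)=[x\cdot y](v^{2n}p).
\end{equation}

\begin{lem}\label{lem: far}
Let $L\in Q$, $t>\|L\|$ and $n\geq0$.
\begin{enumerate}
\item[(i)] There is $L'\in Q$ with $\|L'\|<t$ and $L'(v^{2n}f)=L(f)$ for all $f\in H^\infty$.
\item[(ii)] There are $a_i\in V^n\K_+$ and $b_i\in V^{-n}\K_-$ with
\[
L=\sum_{i\geq1}[a_i\cdot b_i]\quad\text{and}\quad\sum_i\|a_i\|^2=\sum_i\|b_i\|^2<t.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The preadjoint of a weak$^*$-continuous linear isometry maps the open unit ball onto the open unit ball. Applying this to multiplication by $v^{2n}$ on $H^\infty$ gives (i). Applying it to $\Phi$ gives $h_i,k_i\in\H$ with $L'=\sum_i[h_i\cdot k_i]$ and $\sum\|h_i\|^2=\sum\|k_i\|^2<t$. Now take $a_i=V^nh_i$ and $b_i=V^{-n}k_i$, and use \eqref{eq: shift}.
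\end{proof}

\begin{lem}\label{lem: pure}
If $a,b\in\K$, then $\|[z^\alpha(a\cdot b)]\|\to0$ as $\alpha\to\infty$.
\end{lem}

\begin{proof}
Let $\eps>0$. By Lemma \ref{lem: residual}(ii) there are $k\geq0$, $x\in\K_+$ and $y\in\K_-$ with $\|v^{2k}(a\cdot b)-x\cdot y\|_1<\eps$. If $\min_j\alpha_j\geq2k+n$, then
\[
\|[z^\alpha(a\cdot b)]\|\leq\eps+\sup\{|[x\cdot y](v^np)|:p\in\P,\ \|p\|\leq1\}.
\]
For any bounded sequence $(p_n)$ we have $v^np_n\to0$ weak$^*$ in $H^\infty$. As $[x\cdot y]\in Q$, the supremum tends to $0$ as $n\to\infty$.
\end{proof}

\section{The Factorisation Theorem}\label{sec: fact}

\noindent Lemma \ref{lem: far} writes a functional as a sum of vector functionals. We will replace this sum by one random pair of vectors, losing only a fixed proportion of the functional. A \emph{standard complex Gaussian} is a rotation invariant complex Gaussian variable $g$ with $\bE|g|^2=1$.

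\begin{lem}\label{lem: gauss}
There is an absolute constant $\theta<1$ with the following property. Let $a_i,b_i$ be finitely many vectors in a Hilbert space, and put $w^2=\sum\|a_i\|^2+\sum\|b_i\|^2$. Let $a=\sum g_ia_i$ and $b=\sum g_ib_i$, where the $g_i$ are independent standard complex Gaussians. Then
\[
\bE\Big|\ip{a,b}-\sum_i\ip{a_i,b_i}\Big|\leq\frac{\theta w^2}2\quad\text{and}\quad\bE(\|a\|+\|b\|)^4\leq16w^4.
\]
\end{lem}

\begin{proof}
For $|\rho|\leq1$ let
\[
Z_\rho=g_1\,\overline{\big(\bar\rho g_1+(1-|\rho|^2)^{1/2}g_2\big)}-\rho.
\]
Since $\bE|g_1|^4=2$, we have $\bE|Z_\rho|^2=1$. The variable $|Z_\rho|$ is unbounded, so it is not constant, and hence $\bE|Z_\rho|<1$. By continuity in $\rho$, the number $\theta=\max_\rho\bE|Z_\rho|$ is less than $1$.

Let $(e_k)$ be an orthonormal basis for the span of the given vectors. Put $A_k=\ip{a,e_k}$ and $B_k=\ip{b,e_k}$, with variances $\sigma_k^2$ and $\tau_k^2$. Then $A_k\overline{B_k}-\bE A_k\overline{B_k}$ is distributed as $\sigma_k\tau_kZ_\rho$ for some $\rho$. Summing over $k$, the first expectation is at most $\theta\sum\sigma_k\tau_k\leq\theta w^2/2$.

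Minkowski's inequality applied to $\|a\|^2=\sum|A_k|^2$ gives $\bE\|a\|^4\leq2(\sum\sigma_k^2)^2$, and similarly for $b$. Thus $(\bE(\|a\|+\|b\|)^4)^{1/4}\leq2^{1/4}\sqrt2\,w\leq2w$.
\end{proof}

When a random pair is added to an existing pair, cross terms appear. By Lemma \ref{lem: vanish} only their residual parts matter. We will cancel these at the points where a residual component is large, and show that they contribute little elsewhere.

\begin{lem}\label{lem: step}
There are absolute constants $\theta_1<1$ and $C$ with the following property. Let $x\in\K_+$, $y\in\K_-$ and $L\in Q$, and put $t=\|L-[x\cdot y]\|$. Then there are $x'\in\K_+$ and $y'\in\K_-$ with
\[
\|L-[x'\cdot y']\|\leq\theta_1t\quad\text{and}\quad\|x'-x\|^2+\|y'-y\|^2\leq Ct.
\]
\end{lem}

\begin{proof}
We may assume that $t>0$. Fix $0<\delta\leq1/2$ so that $\theta_1=\theta+20\sqrt\delta<1$. Choose $n$ as in Lemma \ref{lem: vanish} for $x$, $y$ and $\eps=\delta\sqrt t$. Apply Lemma \ref{lem: far}(ii) to $(1-\delta/2)(L-[x\cdot y])$ and truncate the series. We obtain finitely many $a_i\in V^n\K_+$ and $b_i\in V^{-n}\K_-$ such that, with $m=\sum a_i\cdot b_i$,
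\[
\sum\|a_i\|^2\leq t,\qquad\sum\|b_i\|^2\leq t,\qquad\|L-[x\cdot y]-[m]\|\leq\delta t.
\]
Let $a=\sum g_ia_i$ and $b=\sum g_ib_i$ as in Lemma \ref{lem: gauss}. Define functions on $\bT^d$ by
\begin{gather*}
w=\Big(\sum|a_i|^2+\sum|b_i|^2\Big)^{1/2},\qquad r=|a|+|b|,\qquad c=a\cdot R_+y+R_-x\cdot b,\\
s=\max\{|R_+y|,|R_-x|\},\qquad s'=\max\{|R_+(y+b)|,|R_-(x+a)|\}.
\end{gather*}
The functions $w$ and $s$ are not random, and $\int w^2\,d\mu\leq2t$. At almost every point,
\begin{equation}\label{eq: pointwise}
|c|\leq rs,\qquad s\leq s'+r,\qquad\bE r^4\leq16w^4,\qquad\bE|a\cdot b-m|\leq\theta w^2/2.
\end{equation}

Let $G$ be the random set where $w>0$ and $s'\geq\delta^2w$. Let $G_1$ be the part of $G$ where $s'=|R_+(y+b)|$, and let $G_2=G\setminus G_1$. Define
\[
\xi=-1_{G_1}\frac{c}{(s')^2}R_+(y+b)\quad\text{and}\quad\eta=-1_{G_2}\frac{\bar c}{(s')^2}R_-(x+a).
\]
On $G$ we have $|\xi|+|\eta|=|c|/s'\leq r+r^2/(\delta^2w)$. Hence, by \eqref{eq: pointwise},
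\begin{equation}\label{eq: cost}
\big(\bE(r+|\xi|+|\eta|)^2\big)^{1/2}\leq4w+4\delta^{-2}w\leq8\delta^{-2}w.
\end{equation}
In particular $\xi\in\R_+$ and $\eta\in\R_-$ almost surely. Put $x'=x+a+\xi\in\K_+$ and $y'=y+b+\eta\in\K_-$. We have $\xi\cdot\eta=0$ and $\xi\cdot(y+b)+(x+a)\cdot\eta=-c1_G$. Therefore
\[
x'\cdot y'=x\cdot y+a\cdot b+(a\cdot y+x\cdot b-c)+c1_{G^c}.
\]
By the choice of $n$ it follows that $\|L-[x'\cdot y']\|\leq\Delta$, where
\[
\Delta=\delta t+\|a\cdot b-m\|_1+\delta\sqrt t\,(\|a\|+\|b\|)+\|c1_{G^c}\|_1.
\]

We claim that at almost every point
\begin{equation}\label{eq: bad}
\bE\big(|c|1_{G^c}\big)\leq8\sqrt\delta\,w^2.
\end{equation}
If $w=0$ then $c=0$. If $s\leq\delta w$, then $\bE|c|\leq\delta w\,\bE r\leq2\delta w^2$. Suppose then that $s>\delta w>0$. If the point lies outside $G$, then $s'<\delta s$. By \eqref{eq: pointwise} this forces $s\leq2r$, and so $|c|\leq2r^2$.

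To estimate the probability that $s'<\delta s$, suppose that $s=|R_+y|$. The event implies that $|1+\gamma|<\delta$, where $\gamma=(b\cdot R_+y)/s^2$. The distribution of $\gamma$ is rotation invariant, so the probability is at most $\pi^{-1}\arcsin\delta\leq\delta$. If instead $s=|R_-x|$, we use $\gamma=(a\cdot R_-x)/s^2$. The Cauchy--Schwarz inequality now gives $\bE(|c|1_{G^c})\leq2(\bE r^4)^{1/2}\sqrt\delta$, which proves \eqref{eq: bad}.

Integrating \eqref{eq: pointwise} and \eqref{eq: bad} we obtain
\[
\bE\Delta\leq(\theta+3\delta+16\sqrt\delta)t\leq(\theta+19\sqrt\delta)t.
\]
By \eqref{eq: cost}, the variable $\Gamma=\|x'-x\|^2+\|y'-y\|^2$ satisfies $\bE\Gamma\leq128\delta^{-4}t$. With $C=128\delta^{-9/2}$ we therefore have $\bE(\Delta+\Gamma/C)\leq\theta_1t$. Any outcome for which $\Delta+\Gamma/C\leq\theta_1t$ gives the required vectors.
\end{proof}

We can now prove the first main result.

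\begin{thm}\label{thm: fact}
There is an absolute constant $C_0$ with the following property. Let $T$ be a tuple of class $\bA$ with a unitary dilation; for example, any pair of class $\bA$. If $x\in\K_+$, $y\in\K_-$ and $L\in Q$, then there are $x'\in\K_+$ and $y'\in\K_-$ with
\[
[x'\cdot y']=L\quad\text{and}\quad\|(x'-x,y'-y)\|\leq C_0\|L-[x\cdot y]\|^{1/2}.
\]
If $x,y\in\H$, then $x'$ and $y'$ can be chosen in $\H$.

In particular, for every weak$^*$-continuous functional $\omega$ on $\fA_T$ there are $h,k\in\H$ with $\|h\|\,\|k\|\leq C_0^2\|\omega\|$ and $\omega(A)=\ip{Ah,k}$ for all $A\in\fA_T$.
\end{thm}

\begin{proof}
Let $t=\|L-[x\cdot y]\|$. Starting from $(x_0,y_0)=(x,y)$, Lemma \ref{lem: step} gives pairs $(x_k,y_k)\in\K_+\times\K_-$ with
\[
\|L-[x_k\cdot y_k]\|\leq\theta_1^kt\quad\text{and}\quad\|(x_{k+1}-x_k,y_{k+1}-y_k)\|\leq(C\theta_1^kt)^{1/2}.
\]
These pairs converge in norm, and their limit has the required properties with $C_0=\sqrt C/(1-\sqrt{\theta_1})$. If $x,y\in\H$, then by \eqref{eq: compress} we may replace $x',y'$ by $Px',Py'$. For the last statement take $x=y=0$ and $L=\omega\circ\Phi$.
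\end{proof}

\begin{cor}\label{cor: inv}
The weak$^*$ and weak operator topologies agree on $\fA_T$, and $T$ has a non-trivial common invariant subspace.
\end{cor}

\begin{proof}
The first statement is immediate. For the second, choose $h,k\in\H$ with $\ip{p(T)h,k}=p(0)$ for all $p\in\P$. The closure $\M$ of $\{p(T)h:p(0)=0\}$ is invariant and orthogonal to $k\neq0$. If $\M=\{0\}$, then the line through $h$ is invariant. This line is a proper subspace, since $\fA_T$ is infinite dimensional.
\end{proof}

\section{Hyperreflexivity}\label{sec: hyper}

\noindent Throughout this section we fix $X\in\B(\H)$, and write $\kappa=\kappa(X)$ and
\[
\beta(x,y)=\ip{XPx,Py}\qquad(x,y\in\K).
\]
If $x\in\K_+$, $y\in\K_-$ and $[x\cdot y]=0$, then by \eqref{eq: compress} the vector $Py$ is orthogonal to the invariant subspace generated by $Px$. Hence
\begin{equation}\label{eq: kappa}
|\beta(x,y)|\leq\kappa\|(x,y)\|^2\qquad(x\in\K_+,\ y\in\K_-,\ [x\cdot y]=0).
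\end{equation}
Our task is to extend \eqref{eq: kappa} from one pair of vectors to a sum of pairs. Once again the obstacle is the residual cross terms.

\subsection{Cancelling a residual term}
We first show that a residual term $c$ can be removed at a cost to $\beta$ which is linear in $c$. Linearity is what will allow us to average the cost away.

\begin{lem}\label{lem: cancel}
There are functions $\varphi_+,\varphi_-\in L^\infty(\mu)$ with the following property, for either choice of sign. Let $x\in\K_+$, $y\in\K_-$ and $\eps>0$, and let $c\in L^1(\mu)$ vanish off $E_\pm$. Then there are $x'\in\K_+$ and $y'\in\K_-$ such that
\begin{enumerate}
\item[(i)] $[x'\cdot y']=[x\cdot y]-[c]$,
\item[(ii)] $\|(x',y')\|\leq3\|(x,y)\|+2\|c\|_1^{1/2}+\eps$,
\item[(iii)] $\re\beta(x',y')\geq\re\big(\beta(x,y)-\int\varphi_\pm c\,d\mu\big)-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with $E_+$, and write $\zeta=\zeta_+$. Let $\mathfrak m$ be a translation invariant mean on $\ell^\infty(\bN^d)$. The formula
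\[
(f,g)\mapsto\mathfrak m\big(\alpha\mapsto\beta(U^{-\alpha}f\zeta,U^{-\alpha}g\zeta)\big)
\]
defines a bounded sesquilinear form on $L^2(E_+,\mu)$. It is unchanged when $f$ and $g$ are both multiplied by $\bar z_j$. The operator representing it therefore commutes with the maximal abelian algebra $L^\infty(E_+,\mu)$. So the form equals $\int\varphi_+f\bar g\,d\mu$ for a bounded function $\varphi_+$.

Now let $x$, $y$ and $c$ be given. Put
\[
g=(2|y|+|c|^{1/2})1_{E_+},\qquad f=c/g,\qquad k=\zeta\cdot y.
\]
Here and below, quotients are taken to be zero where $g=0$. Note that $fg=c$, $|f|\leq|c|^{1/2}$ and $|k|\leq g/2$. For $u=z^\alpha$ and $\lambda\in\bT$ define
\[
x_\lambda=x-\frac{c}{k+\lambda ug}\,\zeta\quad\text{and}\quad y_\lambda=y+\bar\lambda\bar ug\zeta .
\]
Since $|k+\lambda ug|\geq g/2$, we have $x_\lambda\in\K_+$ and
\begin{equation}\label{eq: size}
\|x_\lambda\|\leq\|x\|+2\|c\|_1^{1/2},\qquad\|y_\lambda\|\leq3\|y\|+\|c\|_1^{1/2}.
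\end{equation}
Since $\zeta\cdot y_\lambda=k+\lambda ug$, we also have
\begin{equation}\label{eq: product}
x_\lambda\cdot y_\lambda=x\cdot y-c+\lambda u\,(x\cdot g\zeta).
\end{equation}

Expand
\[
\frac{c}{k+\lambda ug}=\sum_{j\geq0}\bar\lambda^{\,j+1}\,\bar uf\,(-\bar uk/g)^j.
\]
The series converges in $L^2(\mu)$, uniformly in $\lambda$. Integrating against normalised Lebesgue measure on $\bT$, only two terms survive:
\begin{equation}\label{eq: average}
\int_\bT\beta(x_\lambda,y_\lambda)\,d\lambda=\beta(x,y)-\beta(U^{-\alpha}f\zeta,U^{-\alpha}g\zeta).
\end{equation}
The mean of the last term over $\alpha$ is $\int\varphi_+c\,d\mu$, and by translation invariance the mean depends only on those $\alpha$ with $\min_j\alpha_j\geq n$. So for each $n\geq1$ we can choose such an $\alpha$, and then a $\lambda$, for which $(x_n,y_n)=(x_\lambda,y_\lambda)$ satisfies
\[
\re\beta(x_n,y_n)\geq\re\Big(\beta(x,y)-\int\varphi_+c\,d\mu\Big)-\frac1n .
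\]

Let $\tilde y_n$ be the projection of $y_n$ onto $\K_-$. By Lemma \ref{lem: residual}(ii), $\|y_n-\tilde y_n\|\to0$. By \eqref{eq: product} and Lemma \ref{lem: pure}, the functionals $[x_n\cdot\tilde y_n]\in Q$ converge in norm to $[x\cdot y]-[c]$. In particular this limit lies in $Q$. Theorem \ref{thm: fact} now gives pairs $(x_n',y_n')\in\K_+\times\K_-$ which satisfy (i) and whose distance from $(x_n,y_n)$ tends to $0$. By \eqref{eq: size} they satisfy (ii) and (iii) for large $n$.

For $E_-$ take $\zeta=\zeta_-$, and define $\varphi_-$ using $U^\alpha$ in place of $U^{-\alpha}$. Put $g=(2|x|+|c|^{1/2})1_{E_-}$, $f=c/g$ and $k=x\cdot\zeta$, and let
\[
x_\lambda=x+\lambda ug\zeta\quad\text{and}\quad y_\lambda=y-\overline{\Big(\frac{c}{k+\lambda ug}\Big)}\,\zeta .
\]
The last term in \eqref{eq: product} becomes $\lambda u(g\zeta\cdot y)$, and the last term in \eqref{eq: average} becomes $\beta(U^\alpha g\zeta,U^\alpha\bar f\zeta)$. Now $y_\lambda\in\K_-$, and it is $x_n$ that we project, onto $\K_+$. The rest of the argument is unchanged.
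\end{proof}

\subsection{The distance formula}

\begin{defn}
A \emph{receding sequence} for $L\in Q$, with \emph{bound} $r$ and \emph{value} $\tau$, is a sequence of pairs $(a_n,b_n)\in V^n\K_+\times V^{-n}\K_-$ with
\[
[a_n\cdot b_n]=L,\qquad\|(a_n,b_n)\|\leq r,\qquad\beta(a_n,b_n)\to\tau.
\]
\end{defn}

Every $L\in Q$ has a receding sequence with bound $2C_0\|L\|^{1/2}$. Indeed, for $L\neq0$ and each $n$, take $L'$ from Lemma \ref{lem: far}(i) with $\|L'\|<4\|L\|$. Factor $L'=[x\cdot y]$ by Theorem \ref{thm: fact}, and use the pair $(V^nx,V^{-n}y)$. Since the spaces $V^{\pm n}\K_\pm$ decrease, we may then pass to a subsequence along which $\beta$ converges.

The constant in the next proposition does not depend on the number of terms.

\begin{prop}\label{prop: merge}
Suppose that $L_1,\ldots,L_m\in Q$ have receding sequences with bounds $r_i$ and values $\tau_i$. Let $x\in\K_+$ and $y\in\K_-$ satisfy $[x\cdot y]+\sum_iL_i=0$. Then
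\[
\Big|\beta(x,y)+\sum_{i=1}^m\tau_i\Big|\leq484\,\kappa\rho,\quad\text{where }\rho=\|(x,y)\|^2+\sum_{i=1}^mr_i^2.
\]
\end{prop}

\begin{proof}
Multiplying $X$ by a scalar of modulus one, we need only bound the real part from above. Let $0<\eps<1$ and put $(a_0,b_0)=(x,y)$. By Lemma \ref{lem: vanish} we can choose $(a_i,b_i)$ from the $i$th receding sequence, for $i=1,\ldots,m$ in turn, so that $|\beta(a_i,b_i)-\tau_i|<\eps$ and
\[
\|[a_i\cdot b_j]-[a_i\cdot R_+b_j]\|<\eps,\qquad\|[a_j\cdot b_i]-[R_-a_j\cdot b_i]\|<\eps\qquad(j<i).
\]
For a choice of signs $s\in\{-1,1\}^{m+1}$ put
\begin{align*}
x_s&=\sum_{i=0}^ms_ia_i,& c_s^+&=\sum_{j<i}s_is_j\,(a_i\cdot R_+b_j),\\
y_s&=\sum_{i=0}^ms_ib_i,& c_s^-&=\sum_{j<i}s_is_j\,(R_-a_j\cdot b_i).
\end{align*}
The function $c_s^\pm$ vanishes off $E_\pm$. Since $\sum_{i=0}^m[a_i\cdot b_i]=0$,
\[
\|[x_s\cdot y_s]-[c_s^+]-[c_s^-]\|\leq m(m+1)\eps.
\]

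Apply Lemma \ref{lem: cancel} to $(x_s,y_s)$ and $c_s^+$, and then to the resulting pair and $c_s^-$. This gives a pair whose functional has norm at most $m(m+1)\eps$. By Theorem \ref{thm: fact}, it lies within $C_0(m(m+1)\eps)^{1/2}$ of a pair whose functional is zero. All of these vectors are bounded independently of $\eps$. So \eqref{eq: kappa} gives
\begin{align*}
\re\Big(\beta(x_s,y_s)&-\int\varphi_+c_s^+\,d\mu-\int\varphi_-c_s^-\,d\mu\Big)\\
&\leq\kappa\big(9\|(x_s,y_s)\|+6\|c_s^+\|_1^{1/2}+2\|c_s^-\|_1^{1/2}\big)^2+o(1)\\
&\leq121\,\kappa\big(\|(x_s,y_s)\|^2+\|c_s^+\|_1+\|c_s^-\|_1\big)+o(1),
\end{align*}
where $o(1)\to0$ as $\eps\to0$, with $m$ fixed.

Now average over $s$. We have $\bE c_s^\pm=0$ and $\bE\beta(x_s,y_s)=\sum_i\beta(a_i,b_i)$. Also $\bE\|(x_s,y_s)\|^2\leq2\rho$. The products $s_is_j$ with $j<i$ are orthonormal, so
\[
\bE\|c_s^\pm\|_1\leq\int\Big(\sum_i|a_i|^2\Big)^{1/2}\Big(\sum_i|b_i|^2\Big)^{1/2}d\mu\leq\rho.
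\]
Hence $\re\sum_{i=0}^m\beta(a_i,b_i)\leq484\,\kappa\rho+o(1)$. Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{thm}\label{thm: hyper}
Let $T$ be a tuple of class $\bA$ with a unitary dilation; for example, any contraction or any pair of class $\bA$. Then
\[
\dist(X,\fA_T)\leq484(1+8C_0^2)\,\kappa(X)\qquad(X\in\B(\H)).
\]
Thus $\fA_T$ is hyperreflexive, and in particular reflexive.
\end{thm}

\begin{proof}
Let $\omega$ be a weak$^*$-continuous functional on $\B(\H)$ which has norm at most $1$ and annihilates $\fA_T$. By the Hahn--Banach theorem it suffices to bound $|\omega(X)|$. Write $\omega=\sum_i\ip{\,\cdot\,h_i,k_i}$, where $\|h_i\|=\|k_i\|$ and $\sum\|h_i\|^2\leq1$. The functionals $L_i=[h_i\cdot k_i]$ sum to zero. For each $i$ choose a receding sequence for $L_i$ with bound $2C_0\|h_i\|$, and let $\tau_i$ be its value.

First apply Proposition \ref{prop: merge} to the pair $(h_i,-k_i)$ and the single functional $L_i$. This gives
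\[
|\tau_i-\beta(h_i,k_i)|\leq484\,\kappa(1+4C_0^2)\|h_i\|^2.
\]
Next, by Theorem \ref{thm: fact}, write $\sum_{i>m}L_i=[x_m\cdot y_m]$ with $\|(x_m,y_m)\|\to0$. Proposition \ref{prop: merge}, applied to $(x_m,y_m)$ and $L_1,\ldots,L_m$, gives
\[
\limsup_{m\to\infty}\Big|\sum_{i=1}^m\tau_i\Big|\leq484\,\kappa\cdot4C_0^2.
\]
Since $\omega(X)=\sum_i\beta(h_i,k_i)$, the two estimates together prove the theorem.
\end{proof}

\section{Dominating Spectrum}\label{sec: spec}

\noindent We now drop the assumption that $T$ is of class $\bA$, and give a spectral condition for the existence of invariant subspaces. A set $\Lambda\subseteq\mathbb C^d$ is \emph{dominating} if
\[
\sup\{|f(\lambda)|:\lambda\in\Lambda\cap\bD^d\}=\|f\|\qquad(f\in H^\infty).
\]
We need only one fact about the Taylor spectrum $\sigma(T)$: if $\sum_j(T_j-\lambda_j)B_j=I$ for operators $B_j$ which commute with every $T_i$, then $\lambda\notin\sigma(T)$ \cite{Tay}.

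The following lemma is known; compare \cite{Apo, Esc}. We include its short proof.

\begin{lem}\label{lem: calculus}
Let $T$ be a commuting tuple with $\|p(T)\|\leq\|p\|$ for all $p\in\P$. Suppose that for each $j$ either $T_j^n\to0$ or $T_j^{*n}\to0$ strongly. Then $p\mapsto p(T)$ extends to a weak$^*$-continuous contractive homomorphism $\Phi$ of $H^\infty$.
\end{lem}

\begin{proof}
Fix $N$, and let $W_j$ be convolution in the $j$th variable with the de la Vall\'ee Poussin kernel of order $N$. It has norm at most $3$, and it fixes the monomials of degree at most $N$ in $z_j$. With $W=W_1\cdots W_d$, the polynomial $Wp$ depends on only finitely many Taylor coefficients of $p$. Moreover
\[
p-Wp=\sum_j(I-W_j)W_1\cdots W_{j-1}p=\sum_jz_j^Np_j,
\]
where $p_j\in\P$ and $\|p_j\|\leq4\cdot3^{d-1}\|p\|$. Hence for $x,y\in\H$,
\[
|\ip{(p-Wp)(T)x,y}|\leq4\cdot3^{d-1}\|p\|\sum_j\min\{\|T_j^Nx\|\|y\|,\|x\|\|T_j^{*N}y\|\}.
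\]
Letting $N\to\infty$, we see that $p\mapsto\ip{p(T)x,y}$ is a norm limit of elements of $Q$, and so lies in $Q$. Its extension to $H^\infty$ defines $\ip{\Phi(f)x,y}$. The map $\Phi$ is contractive and weak$^*$-continuous. It is multiplicative because $\P$ is weak$^*$ dense and multiplication is separately weak$^*$-continuous.
\end{proof}

\begin{thm}\label{thm: taylor}
Let $T$ be a commuting pair of contractions, or more generally a commuting $d$-tuple with a unitary dilation. Suppose that $\sigma(T)$ is dominating. Then either some $T_j$ has a non-trivial hyperinvariant subspace, or $T$ is of class $\bA$ and $\fA_T$ is hyperreflexive. In both cases $T$ has a non-trivial common invariant subspace.
\end{thm}

\begin{proof}
Suppose that no $T_j$ has a non-trivial hyperinvariant subspace. Since $\sigma(T)$ meets $\bD^d$, no $T_j$ is a scalar of modulus one. A theorem of Sz.-Nagy and Foias \cite[Theorem II.5.4]{SNF} says that a contraction $S$, for which neither $S^n$ nor $S^{*n}$ tends strongly to $0$, is either a scalar of modulus one or has a non-trivial hyperinvariant subspace. The dilation gives $\|p(T)\|\leq\|p\|$ for $p\in\P$. So Lemma \ref{lem: calculus} applies and provides $\Phi$.

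Let $f\in H^\infty$ and $\lambda\in\sigma(T)\cap\bD^d$. Taking differences in one variable at a time, we can write $f-f(\lambda)=\sum_j(z_j-\lambda_j)f_j$ with $f_j\in H^\infty$. If $\Phi(f)-f(\lambda)$ were invertible, then the operators $B_j=\Phi(f_j)(\Phi(f)-f(\lambda))^{-1}$ would show that $\lambda\notin\sigma(T)$. Hence $|f(\lambda)|\leq\|\Phi(f)\|$. As $\sigma(T)$ is dominating, $\Phi$ is isometric, and $T$ is of class $\bA$. Theorem \ref{thm: hyper} and Corollary \ref{cor: inv} now apply.

In the remaining case, a hyperinvariant subspace for one $T_j$ is invariant for the whole tuple.
\end{proof}

For pairs, Theorem \ref{thm: taylor} removes the stability assumption from the invariant subspace theorem of \cite{AM}. It also contains the corresponding statements for the Harte spectrum in \cite{Esc, KO}. For $d\geq3$ it does not cover tuples which satisfy von Neumann's inequality but have no unitary dilation.

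\end{document}
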